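# A better-than-2 approximation for minimum-cost strong connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $(2-\delta)$-approximation for the minimum-cost strongly connected spanning subgraph problem with arbitrary nonnegative costs, where $\delta>0$ is an absolute constant. The guarantee is relative to the cut LP, whose integrality gap is therefore less than 2. The algorithm samples an arborescence from a maximum-entropy distribution and completes it optimally.

## 1. Introduction

Given a strongly connected digraph with $n$ vertices, $m$ arcs and costs $c\ge0$, we seek a cheapest strongly connected spanning subgraph. Write $\mathrm{in}(S)$ and $\mathrm{out}(S)$ for the arcs entering and leaving $S$, and let

$$\mathrm{LP}=\min\{c\cdot x:\ x\ge0,\ x(\mathrm{in}(S))\ge1\text{ for all }\emptyset\ne S\subsetneq V\}.$$

**Previous results.** Frederickson and JáJá [7] showed in 1981 that the union of a cheapest out-arborescence and a cheapest in-arborescence is a 2-approximation. Its cost is at most $2\,\mathrm{LP}$. Laekhanukit, Oveis Gharan and Singh [13] showed that the integrality gap is at least $3/2$. Hershkowitz, Kehne and Ravi [11] round half-integral solutions within $3/2$.

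More is known for unit costs. Khuller, Raghavachari and Young [12] obtained about $1.64$. Vetta [16] and Berman, DasGupta and Karpinski [4] gave $3/2$. Hajiaghayi and Yun [10] recently obtained $3/2-\varepsilon_0$ with $\varepsilon_0>2^{-331}$. They record that 2 remains the best factor for general costs.

**Theorem 1.** There are an absolute constant $\delta>0$ and a randomized polynomial-time algorithm that, for arbitrary nonnegative costs, returns a strongly connected spanning subgraph of expected cost at most $(2-\delta)\,\mathrm{LP}$.

The same ratio follows for strong connectivity augmentation. It also follows for the weighted minimum equivalent digraph problem with required arcs, the weighted form of the problem in [4]. To see this, give the required arcs cost zero, solve each strong component, and add a cheapest arc for each covering pair of components. The constant $\delta$ is extremely small, and I have not tried to optimize it.

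**Outline.** We sample an out-arborescence $T$ and an in-arborescence $F$. The dual cost of each splits into *runs*, which are stretches where the tree has little freedom.

- If $F$ offers a route along part of a run of $T$, that part can be deleted at no extra dual cost (§4).
- Most runs can be made to follow independent proposals with constant probability (§5).
- If $T$ is expensive to complete, the dual of the completion problem identifies many runs where sharing a single arc with $F$ creates such a route (§6).
- A weak coupling of $T$ and $F$ then shows that $F$ is cheap to complete (§7).

The coupling is used only in the analysis. Maximum-entropy rounding goes back to Asadpour et al. [3].

## 2. Tools

Fix a root $r$. Unqualified arborescences are out-arborescences.

**Fact A (Edmonds [6]).** Call an arc saturated when the values of the sets it leaves add up to its cost. Start with all values zero. Raise at unit rate the value of every sink strong component of the saturated arcs that does not contain $r$.

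The resulting *canonical dual* is feasible, and its value is the minimum cost of an in-arborescence. Its positive sets are laminar and strongly connected. Moreover, every $x\ge0$ with $x(\mathrm{out}(U))\ge1$ for all nonempty $U\not\ni r$ dominates a convex combination of in-arborescences. The reversed statements hold for out-arborescences.

The canonical dual is *local*: the value of $U$ depends only on the costs of arcs with tail in $U$. Indeed, the process inside $U$ is autonomous until an arc leaving $U$ saturates, and after that $U$ is never raised.

A random arborescence is *weighted* if its probability is proportional to a product of arc weights.

**Fact B (Aldous–Broder [1, 5]; see [8] for nonreversible walks).** For an irreducible walk on a finite multidigraph, the first-entrance arcs form a weighted arborescence rooted at the start. The weights are the stationary arc frequencies.

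Any positive weights on a strongly connected digraph can be realized this way. Use the time reversal of the walk that moves backwards along entering arcs, chosen in proportion to their weights.

The next lemma combines Gurvits's theorem [9] with an argument of Anari, Oveis Gharan and Vinzant [2]; compare [15]. Entropies are in nats.

**Lemma 2.** If $e_1,\dots,e_k$ are the arcs entering the $k$ nonroot vertices of a weighted arborescence, then $\sum_iH(e_i)-H(e_1,\dots,e_k)\le k$.

*Proof.* Delete the arcs entering the root. Let $A$ be the arborescence, with weights $\lambda$, partition function $Z$ and marginals $x$. The spanning-tree polynomial $Q$ of the underlying multigraph is homogeneous and real stable, hence log-concave on the nonnegative orthant. Jensen's inequality gives

$$\log Q(t)\ge \mathbb E\log Q(t\,\mathbf 1_A/x)=\sum_ex_e\log(t_e/x_e).$$

Substitute $t_e=\lambda_eu_{\mathrm{head}(e)}$. The result $P(u)$ is real stable and homogeneous of degree $k$ in $k$ variables, and its coefficient of $u_1\cdots u_k$ is $Z$. Gurvits's theorem states that this coefficient is at least $e^{-k}\inf_{u>0}P(u)/\prod u_i$. Hence $\log Z\ge\sum x_e\log(\lambda_e/x_e)-k$. Finally, $H(A)=\log Z-\sum x_e\log\lambda_e$. ∎

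## 3. The algorithm

Put $\eta=10^{-14}$ and $\varepsilon=10^{-9}$. The constant $\zeta>0$ is chosen last, sufficiently small. Constants in $O(\cdot)$ depend neither on $\zeta$ nor on the instance.

If $\mathrm{LP}=0$, the algorithm of [7] suffices. Otherwise delete the arcs costing more than $m\,\mathrm{LP}/\zeta^5$. They carry total LP mass at most $\zeta^5$, so LP grows by a factor of at most $1/(1-\zeta^5)$. Rescale so that $\mathrm{LP}=1$. It suffices to achieve expected cost $2-\zeta^4$.

**Step 1.** Minimize $c\cdot x^++c\cdot x^-+\zeta^2c\cdot z$ subject to

$$x^\pm\ge0,\qquad(1-\zeta)z\le x^\pm\le z,\qquad x^+(\mathrm{in}(S))\ge1,\quad x^-(\mathrm{out}(S))\ge1\quad(\emptyset\ne S\not\ni r).$$

Keep only the arcs in the support of $z$. They form a strongly connected digraph.

**Step 2.** Let $u^\pm,v^\pm\ge0$ be optimal multipliers of the upper and lower bounds on $x^\pm$ in terms of $z$. Put $c^\pm=c+u^\pm-v^\pm$. Then $c^\pm\ge0$, and $x^\pm$ minimizes $c^\pm$ subject to nonnegativity and its own cut constraints.

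Let $y^\pm$ be the canonical duals for $c^\pm$. Let $\mathcal L^\pm$ consist of their positive sets and all singletons other than $\{r\}$. By complementary slackness, $c^+_e$ is the total $y^+$-value of the sets entered by $e$, and $x^+(\mathrm{in}(S))=1$ whenever $y^+_S>0$.

Call an arborescence *tight* if it enters every set of $\mathcal L^+$ exactly once. Choose $\bar p^+\le x^+$ in the arborescence polytope. It is a convex combination of tight arborescences. Choose $\bar p^-$ symmetrically.

**Step 3.** Find positive weights $\lambda$ such that the law $\Pr[T]\propto\prod_{e\in T}\lambda_e$ on tight arborescences has marginals $p^+$ with $\sum_e(1+c_e)|p^+_e-\bar p^+_e|\le\zeta^2$. Sample $T$. Symmetrically sample an in-arborescence $F$, with marginals $p^-$.

**Step 4.** Let $f^-(T)$ be the minimum cost of an in-arborescence when the arcs of $T$ are free. Define $f^+(F)$ symmetrically. Return the best of three solutions: the optimal completion of $T$, the optimal completion of $F$, and the solution of [7].

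Step 3 takes polynomial time. Partition functions are computed bottom-up on $\mathcal L^+$ by the matrix-tree theorem (see §4.1), which also gives marginals and sampling. The function $\theta\mapsto\log\sum_Te^{\theta(T)}-\theta\cdot\bar p^+$ is nonnegative, is at most $n\log m$ at zero, and has Hessian norm at most $n$. Gradient descent therefore makes its gradient $p^+-\bar p^+$ inverse-polynomially small in polynomially many steps.

**From now on, assume for contradiction that all three solutions have expected cost greater than $2-\zeta^4$.**

**Lemma 3.** The following statements and their reversals hold.

1. $0\le c^+\le3c$.
2. Both $\sum c_e|p_e^+-p_e^-|$ and $\sum p^+_e|c^+_e-c_e|$ are $O(\zeta)$. Both $c\cdot p^+$ and $\sum y^+_S$ are $1+O(\zeta)$.
3. If every arc of $Q$ enters a nonsingleton set of $\mathcal L^+$, then $p^+(Q)\ge(1-\zeta)p^-(Q)-O(\zeta)$.
4. $\mathbb Ef^-(T)\ge1-O(\zeta)$.

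*Proof.* Each cheapest arborescence costs at most 1, so by assumption each costs more than $1-\zeta^4$. Step 1 has value at most $2+\zeta^2$. Hence $c\cdot z\le1+2\zeta^2$ and $c\cdot(z-\bar p^\pm)=O(\zeta^2)$. In particular, the arcs with $x^+_e=(1-\zeta)z_e$ or $x^-_e=(1-\zeta)z_e$ contribute $O(\zeta)$ to $c\cdot z$.

Duality gives $\zeta^2c=u^++u^--(1-\zeta)(v^++v^-)$. On the retained arcs $u^\pm_ev^\pm_e=0$. Since $c^\pm\ge0$, we get $v^\pm\le c$ and then $u^\pm\le2c$. On arcs where neither lower bound is tight, $|c^\pm_e-c_e|\le\zeta^2c_e$. This proves (1) and (2).

On the arcs in (3), $\bar p^+=x^+\ge(1-\zeta)\bar p^-$. Statement (4) follows from (2) and the assumption. ∎

In §§4–6 we write $\mathcal L,y,p$ for $\mathcal L^+,y^+,p^+$. Everything also applies to $F$ with arcs reversed.

## 4. Runs and shortcuts

### 4.1 Generating $T$

View $\mathcal L\cup\{V,\{r\}\}$ as a tree. Define the height $h(S)=y_S+\max h(W)$, where the maximum is over the children of $S$ and is zero for a singleton. Each nonsingleton $S\in\mathcal L$ designates a child of maximum height as its *heir*. Its other children are *side children*.

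Let $Z_W(v)$ be the total weight of the arborescences of $W$ rooted at $v$ that enter each $\mathcal L$-subset of $W$ once if it avoids $v$, and never otherwise. Form $D_S$ from the subgraph on $S$ by contracting the children. Give an arc $e$ entering child $W$ the weight $\lambda_eZ_W(\mathrm{head}(e))$.

Draw a weighted arborescence of $D_V$ rooted at $\{r\}$. For every nonsingleton $S\in\mathcal L$, independently draw the following walks of Fact B on $D_S$:

- from each child, an *early walk*, stopped on reaching the heir;
- from the heir, one *late walk*, stopped when it has visited every child.

Let $\omega$ denote all this randomness.

Assign each $S\in\mathcal L$ an entering arc $g_S$, its *label*, from the top down. The children of $V$ take their arcs in the tree on $D_V$. Given $g_S$, the child containing its head inherits $g_S$. Follow the early walk from that child and then the late walk. Every other child takes the arc by which it is first entered. By Fact B, the labels of the singletons have the law of $T$, and $g_S$ is the arc of $T$ entering $S$.

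The *late label* of a side child is the arc by which the late walk first enters it. A side child is *early* if the early walk that was used visits it, possibly at its start. A side child that is not early receives its late label. Call a side child *weak* if it is early with probability at most $\eta$, and *strong* otherwise.

The *trail* of $S$ is the path from the starting child to the heir in the first-entrance tree of the early walk. Call $S$

- *quiet* if no strong child is early;
- *tame* if, given its trail, it is quiet with probability at least $1-\eta$;
- *calm* if it is both quiet and tame.

**Lemma 4.** If $S'$ is the heir of $S$, then
$$\Pr[g_{S'}=f\mid g_S=g,\ S\text{ not calm}]\le2\eta^{-2}\Pr[g_{S'}=f,\ S\text{ not calm}].$$

*Proof.* Let $\rho$ be the probability on the right. By the Markov property, a walk from any strong child enters $S'$ through $f$ with probability at most $\rho/\eta$. Stopping at the first strong child gives
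$$\Pr[f,\text{ not quiet}\mid g]\le\Pr[\text{not quiet}\mid g]\,\rho/\eta.$$
The trail determines $f$, so $\Pr[f,\text{ not tame}\mid g]\le\Pr[f,\text{ not quiet}\mid g]/\eta$. Add the two bounds and divide by $\Pr[\text{not calm}\mid g]$. ∎

Call a labelling *admissible* if it follows the top-down rule, except that any weak child may take its late label instead. Call $Y\in\mathcal L$ *stable* if every admissible labelling gives it the label $g_Y$.

**Lemma 5.** The set $Y$ is stable with probability at least $1-2\eta$. The probability that some admissible labelling gives it the label $f$ is at most $2\Pr[g_Y=f]$.

*Proof.* Let $W_1\supset\dots\supset W_k\supseteq Y$ be the weak sets containing $Y$. The case $k=0$ is trivial. Trajectory $i$ starts at $W_i$ with its late label and then follows the ordinary rule. Trajectory 0 is the original labelling. Call trajectory $i$ *live* if $W_{i+1},\dots,W_k$ are all early in it. Every admissible labelling reaches $Y$ along a live trajectory.

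Let $N_i$ be the event that $W_i$ is not early in the original labelling, and let $N_0$ be certain. Then $N_i$ is independent of trajectory $i$ and has probability at least $1-\eta$. The events $N_i\cap\{i\text{ live}\}$ are disjoint, and on each of them the original labelling follows trajectory $i$. Summing over $i$ gives the second claim.

For $i<k$, each of these events makes $W_k$ early. So some $i<k$ is live with probability at most $\eta/(1-\eta)$. If none is, $Y$ is stable. ∎

### 4.2 Pieces and runs

For $h(S)>0$, let the *level* of $S$ be $\lfloor\log_{1+\varepsilon}h(S)\rfloor$. Call $S$ *thick* if it contains two disjoint sets of its own level. The other sets of a given level form maximal chains of heirs, called *proper pieces*. Each thick set is a piece by itself. The *parts* of a piece $S_1\supset\dots\supset S_k$ are $S_k$ and the side children of $S_1,\dots,S_{k-1}$.

Give a proper piece $P$ of level $j$ the budget $b(P)=(1+\varepsilon)^{j+1}\ge y(P)$. Nested proper pieces have strictly decreasing levels. Moreover,

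$$\sum_Pb(P)\le8/\varepsilon,\qquad\sum_{S\text{ thick}}y_S\le2\varepsilon.\tag{1}$$

To see this, note that the heights of the tops of the maximal heir chains sum to $\sum y_S\le2$. Each such chain has at most one proper piece per level, which gives the first bound. A maximal heir chain of thick sets of level $j$ has weight at most $\varepsilon(1+\varepsilon)^j$. Its bottom has a side child of level $j$, and charging to that child's height gives the second bound.

Cut each piece between $S_i$ and $S_{i+1}$ whenever $S_i$ is not calm. The resulting intervals, together with their labels, are the *runs* of $\omega$. For a possible run $a$, let $\ell(a)$ be its total $y$-weight and $\pi(a)$ the probability that it occurs.

A *unit* is a pair $(\omega,S)$, with mass $\Pr[\omega]\,y_S$. Its arc is $g_S$, and its run is the run containing $S$. The total mass is $1+O(\zeta)$, and the units with arc $e$ have mass $p_ec^+_e$.

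### 4.3 Shortcuts

Consider a run $a$ with top $Y$, and an in-arborescence $F$. A set $S$ of the run is a *shortcut target* if $Y$ is stable, $g_S\in F$, and $F$ contains a path from the tail of $g_Y$ to the tail of $g_S$. Let $s(a)$ be the largest $y$-weight of an interval from $Y$ to a target, including both ends. If there is no target, let $s(a)=0$.

**Lemma 6.** Under any coupling of $\omega$ and $F$,
$$\mathbb Ef^+(F)\le1+O(\zeta)-\mathbb E\sum_as(a).$$

*Proof.* In each run with a target, take the deepest target $S$ and *reset* every $Z$ with $S\subsetneq Z\subseteq Y$. Relabel from the top down, giving the side children of reset sets their late labels. By induction this labelling is admissible: $Y$ is stable, so the reset sets keep their labels and are quiet. Let $\widetilde T$ be the set of new labels of singletons.

We claim that in $\widetilde T\cup F$ the tail of a set's label reaches the whole set, provided that the set is either not reset or is the top of a reset interval. Use induction on size. For a set that is not reset, follow its tree of children. For a top $Y$, follow $F$ to the tail of $g_S$, reach all of $S$, and then use the late labels to reach the side children from the inside out. Hence $r$ reaches every vertex in $\widetilde T\cup F$.

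An arc of $\widetilde T$ is the label of every set it enters, so each set is entered at most once. For $S\subseteq Z\subseteq Y$, either $g_Z=g_S\in F$, or the head of $g_Z$ lies in a side child of a reset set, in which case $g_Z\notin\widetilde T$. Therefore
$$c^+(\widetilde T\setminus F)\le\sum y_S-\sum_as(a).$$
Lemma 5 gives $\Pr[e\in\widetilde T]\le2p_e$. So replacing $c^+$ by $c$ changes the expectation by $O(\zeta)$. ∎

## 5. Most runs accept proposals

**Lemma 7.** Let $W_1,\dots,W_k\in\mathcal L$ be disjoint subsets of $W_0\in\mathcal L\cup\{V\}$. Let $e_i$ be the label of $W_i$, with $e_0$ constant if $W_0=V$. Let $\pi_i$ be the law of $e_i$, and $q_i$ its law given $e_0,\dots,e_{i-1}$. For $M>2$,
$$\sum_{i=1}^k\Pr[q_i(e_i)>M\pi_i(e_i)]\le2\cdot\mathbf 1_{W_0\ne V}+\frac{3k}{\log(M/2)}.$$

*Proof.* We may assume $W_1\ne W_0$. Contract $W_1,\dots,W_k$, with weights as in §4.1. Given $e_0$, the tree inside $W_0$ is a limit of weighted arborescences: multiply each arc weight by $t$ for every $\mathcal L$-set the arc enters, and let $t\to0$. Generate these arborescences by Fact B. The entropy bounds below pass to a subsequential limit.

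Suppose $W_0\ne V$, and let $W_J$ be the first of the $k$ sets visited. Put $e'_i=e_i$ for $i\ne J$, and $e'_J=*$. Given $J$, the vector $e'$ is independent of $(e_0,e_J)$.

Observe the walk only at $W_1,\dots,W_k$, recording the last arc of each step. By Fact B, its first-entrance tree is a weighted arborescence with random root $W_J$. This is a limit of weighted arborescences with one extra root joined by arcs of vanishing weight. Lemma 2 and data processing give $\sum H(e'_i)-H(e')\le k$. Hence
$$\sum_iI(e'_i;e_0,\dots,e_{i-1})\le\sum_iI(e'_i;J,e'_1,\dots,e'_{i-1})\le k+H(J)\le2k.$$
If $W_0=V$, also observe the walk at $r$. The same bound then holds with $J=0$ and $e'=e$.

Split $q_i=q'_i+q^*_i$ according to whether $J\ne i$ or $J=i$. The negative part of a log-likelihood ratio has mean at most 1. So the probabilities of the events $\{J\ne i,\ q'_i(e_i)>M\pi_i(e_i)/2\}$ sum to at most $3k/\log(M/2)$. In every remaining case with $q_i(e_i)>M\pi_i(e_i)$, either $J=i$, or $J\ne i$ and $q'_i(e_i)<q^*_i(e_i)$. Each of these two events has probability at most $\Pr[J=i]$. ∎

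Let $R$ be a Poisson process of *proposals* on the possible runs, with intensity $\pi$.

**Lemma 8.** There are an absolute constant $\psi>0$, a randomized map $\Phi$, and a set of pairs $(\omega,a)$, called *flexible*, with these properties.

1. $\Phi(R)$ has the law of $\omega$.
2. The units whose run is not flexible have mass at most $3\varepsilon$.
3. If $(\omega_0,a)$ is flexible, then
$$\Pr[\Phi(R+a)=\omega_0\text{ and }R\text{ has no proposal with the same top as }a]\ge\psi\Pr[\omega_0\mid a\text{ occurs}].$$

*Proof.* Activate each proper piece independently with probability $\alpha$. Starting with $W_0=V$, process a *region* $W_0$ as follows. List the unprocessed active pieces in $W_0$ whose tops are maximal, in order of nonincreasing level. For each, reveal its runs from the top down and then the labels of its parts. Afterwards process those parts as regions. At the end, sample the rest of $\omega$ conditionally.

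When a run is to be revealed, let $q$ be its conditional law. If there is exactly one proposal $a$ with the required top, accept it with probability $\min(1,q(a)/\pi(a))$. The probability of accepting $a$ is at most $q(a)$. If nothing is accepted, sample from the residual distribution, so that the overall law is $q$. This proves (1).

The proposals with a given top have total intensity at most 1. So the probability in (3) is at least $e^{-1}\Pr[\omega_0\mid a]$ times
$$\mathbb E_{\rm activation}\big[\mathbf 1_{\text{piece of }a\text{ active}}\min(1,\pi(a)/q(a))\big],$$
with $q$ evaluated along $\omega_0$. Call $(\omega_0,a)$ flexible if this expectation is at least $\alpha/(2M)$. Then (3) holds with $\psi=\alpha/(2eM)$.

Take $M\ge2\eta^{-2}$. By Lemma 4, every run of a proper piece other than the first is flexible. For a first run, $q/\pi$ equals the likelihood ratio of the top's label in Lemma 7. Call an active piece *bad* if this ratio exceeds $M$.

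In a region, apply Lemma 7 for each $j$ to the listed pieces of level at least $j$, and sum the geometric series. The expected budget of the bad pieces in the region is at most
$$\frac2\varepsilon\Big(2b_{\max}\mathbf 1_{W_0\ne V}+\frac{3\sum b}{\log(M/2)}\Big),$$
where the maximum and the sum are over the listed pieces.

Let $B\le8/\varepsilon$ be the total budget, and fix an integer $d$. In a region other than $V$, let $P$ attain $b_{\max}$. There are two cases.

- One of the $d$ nearest proper pieces above $P$ is active. Such pieces $P$ have expected total budget at most $\alpha^2dB$.
- Otherwise $b(P)\le(1+\varepsilon)^{-d}b(P')$, where $P'$ is the proper piece above $P$ lying directly below the nearest active one. Distinct regions give distinct $P'$. The expected total is at most $\alpha(1+\varepsilon)^{-d}B$.

Thus the expected budget of all bad pieces is at most
$$\frac{2\alpha B}{\varepsilon}\Big(2\alpha d+2(1+\varepsilon)^{-d}+\frac3{\log(M/2)}\Big).$$
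Choose $d$, then $\alpha$, then $M$ so that this is at most $\alpha\varepsilon/2$. Given $\omega$, a proper piece whose first run is not flexible is active and bad with probability at least $\alpha/2$. These runs therefore have mass at most $\varepsilon$. Thick sets add at most $2\varepsilon$, by (1). ∎

## 6. The dual of the completion problem

For an arc set $A$, let $\hat y(A)$ be the canonical in-arborescence dual for the costs $c$ with $A$ made free. Put $w=\mathbb E\hat y(T)$. This is a feasible dual for $c$, and $\sum_Uw_U=1+O(\zeta)$ by Lemma 3.

*Mark* a unit with arc $g$ by a set $U$ with $g\in\mathrm{out}(U)$, chosen with probability $w_U/c_g$. These probabilities sum to at most 1. Arcs with $c_g=0$ carry no mass. Call a marked unit *anchored* if $U$ contains the tail of $g_Y$, where $Y$ is the top of its run.

**Lemma 9.** In any set of units of mass at least $1/5$, the anchored marked units have mass at least $10^{-6}$.

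The proof occupies this section. The idea is that if many dual sets lay in the middle of runs, then deleting stretches of those runs from $T$ would produce a dual that overpays arcs.

### 6.1 Negligible cases

Since $c^+\le3c$, the marked units with any given property of $(\omega,g,U)$ have mass at most
$$3\sum_Uw_U\,\mathbb E\,\#\{g\in T\cap\mathrm{out}(U)\text{ with that property}\}.\tag{2}$$

The tree $F$ leaves every $U$ at least once. So Lemma 3 and the feasibility of $w$ give
$$\sum_Uw_U\,\mathbb E\big(|F\cap\mathrm{out}(U)|-1\big)=O(\zeta),\qquad\sum_Uw_U\,|p(\mathrm{out}(U))-1|=O(\zeta).\tag{3}$$
It follows that the unmarked mass is $O(\zeta)$. Call $U$ *regular* if $p(\mathrm{out}(U))\le1+\eta$. Irregular marks also have mass $O(\zeta)$.

Let $X_U$ be the smallest set of $\mathcal L\cup\{V\}$ containing $U$. Consider an arc $g\in T\cap\mathrm{out}(U)$ whose head lies in a child $C$ of $X_U$. Call $g$ *disorderly* unless it is the only such arc with head in $C$ and the tail of $g_C$ lies in $U$.

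**Disorderly arcs have mass $O(\zeta)$.** Let $Q_U$ consist of the arcs with tail in $U$ that either leave $X_U$ or enter a child $C\not\subseteq U$ of $X_U$.

If $F$ leaves $U$ exactly once, then $F$ meets $Q_U$. This is clear if the leaving arc leaves $X_U$. If its head lies in a child $C$, follow $F$ from a vertex of $U\setminus C$ until it enters $C$.

Each arc of $Q_U$ leaves $U$ or enters a nonsingleton set of $\mathcal L$. So (3) and Lemma 3(2, 3) give $\sum_Uw_Up(Q_U)\ge1-O(\zeta)$.

An arc of $T\cap Q_U$ entering $C$ forces an arc of $T\cap\mathrm{out}(U)$ with head in $C$. Hence there are at most $2(|T\cap\mathrm{out}(U)|-|T\cap Q_U|)$ disorderly arcs. Now apply (2) and (3).

Call a marked unit *buried* if $U$ lies in a weak early side child $W$ that is a part of the unit's piece, and the unit's arc is the last arc of the trail of $W$'s parent.

**Buried units have mass at most $5\eta$.** Put
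$$\hat h(Z)=\max_{v\in Z}w\{U:v\in U\subseteq Z\},\qquad\rho(Z)=w\{U:U\subseteq Z\}-\hat h(Z).$$
In any partition of $Z$, call the class containing a fixed maximizing vertex exceptional. Then
$$\rho(Z)\ge\sum_{\text{classes }W}\rho(W)+\sum_{W\text{ not exceptional}}\hat h(W).$$
Apply this from the top down, splitting tops of pieces into their parts, and splitting $V$ and bottoms of pieces into their children. The values $\hat h(W)$ of all nonexceptional parts then sum to at most $\sum w_U$.

A weak part $W$ of a piece $P$ is early with probability at most $\eta$. It therefore contributes buried mass at most $\eta\min(3\hat h(W),y(P))$. Use the second bound for exceptional parts and the first for the rest.

### 6.2 The remaining units

Take a marked unit $(\omega,S,U)$, with run top $Y$, that is not anchored, disorderly or buried. Then $g_S\ne g_Y$. So the tail of $g_S$ lies in an early side child of some $Z$ with $S\subsetneq Z\subseteq Y$. This child is weak because $Z$ is calm. Since the unit is not buried, $X_U\supseteq Z$.

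Suppose $X_U\supsetneq Y$, and let $C$ be its child containing $Y$. The path of $T$ from the tail of $g_C$ to the tail of $g_S$ lies in $U$ and uses $g_Y$. The unit would then be anchored. Consequently
$$S\subsetneq X_U\subseteq Y,\qquad S\not\subseteq U.\tag{4}$$

For $S\subsetneq X_U$ in the same piece, let $C$ be the heir of $X_U$. Define $\mathcal H(U,S)$ to be the event that

- $T$ has exactly one arc leaving $U$ with head in $C$;
- this arc is $g_{S'}$ for some $S\subseteq S'\subseteq C$ such that every $Z$ with $S'\subsetneq Z\subseteq X_U$ is calm.

Put $\chi(U,S)=\Pr[\mathcal H(U,S)]$. Our unit satisfies $\mathcal H(U,S)$. For fixed $U$, these events increase as $S$ decreases. By (2), the remaining units with $\chi(U,S)<\beta$ therefore have mass at most $4\beta$.

### 6.3 Closed sets

Call $U$ *closed* in an arc set if no arc of the set leaves $U$. The value $\hat y_U(T)$ vanishes unless $U$ is closed in $T$.

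Let $\Omega_U$ be the set of acyclic choices of one entering arc for each vertex of $U$, such that every $\mathcal L$-set contained in $U$ is entered exactly once and no other $\mathcal L$-set is entered.

If $U$ is closed in $T$, the arcs of $T$ with head in $U$ form an element of $\Omega_U$. This is because every vertex of an $\mathcal L$-set descends from the head of its label. Replacing these arcs by any other element of $\Omega_U$ gives another tight arborescence in which $U$ is closed.

So, given that $U$ is closed and given all other arcs, this element has the product law on $\Omega_U$. By locality, it determines $\hat y_U$. Let $\bar y_U$ be the mean of $\hat y_U$ under that law, or zero if $\Omega_U$ is empty. Then
$$w_U=\bar y_U\Pr[U\text{ closed in }T].\tag{5}$$

### 6.4 A modified forest

Fix $S\subsetneq Y$ in one piece. Call the sets $Z$ with $S\subsetneq Z\subseteq Y$ the *layers*. Build a forest $T^\circ$ on $Y$ as follows.

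1. Start from the arcs of $T$ inside $Y$.
2. Delete the labels of the layers and of $S$.
3. In every tame layer, give the side children their late labels, and regenerate their interiors by the ordinary rule from the same $\omega$.

For every arc $e$,
$$\Pr[e\in T^\circ\setminus T]\le2\eta\,p_e.\tag{6}$$
Indeed, let $W$ be the side child of a layer that contains the head of $e$, and let $D$ be the event that the late label of $W$ produces $e$. The event $D$ is independent of the parent's label and early walks. So $p_e\ge\Pr[D]\Pr[W\text{ not early}]$, whereas $e\in T^\circ\setminus T$ requires $D$, a tame parent and an early $W$. For weak and strong $W$ alike,
$$\Pr[\text{parent tame},\ W\text{ early}]\le\tfrac{\eta}{1-\eta}\Pr[W\text{ not early}].$$
This proves (6).

Condition on $g_Y$ and on the trails of all layers. The roots of $T^\circ$ are the head of $g_S$ and the heads of the labels of the nontame layers. The trail arcs of each nontame layer, except its last one, are prescribed. Call the roots and the heads of the prescribed arcs *pinned*.

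By Fact B, $T^\circ$ now has the product law on the forests with these roots and prescribed arcs that

- enter neither $S$ nor any layer;
- enter every other $\mathcal L$-subset of $Y$ once if it contains no root, and never otherwise.

Let $U$ satisfy (4). Call it *sealed* if it is closed in $T^\circ$ and contains no pinned vertex. The replacement argument of §6.3 applies to sealed sets, with the same $\Omega_U$. Hence
$$\mathbb E\hat y_U(T^\circ)\ge\bar y_U\Pr[U\text{ sealed}].\tag{7}$$

Every pinned vertex is an ancestor in $T$ of all of $S$, and $S\not\subseteq U$. So $U$ contains no pinned vertex if it is closed in $T$.

The same holds on $\mathcal H(U,S)$. The pinned vertices of layers above $X_U$ lie outside $X_U$. All other pinned vertices lie in $S'$, and one of them in $U$ would force a second arc of $T$ leaving $U$ with head in $C$.

Let $\mathcal K(U,Y)$ be the event that none of the following arcs leaves $U$:

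- the late labels of the side children of the sets $Z$ with $X_U\subseteq Z\subseteq Y$;
- the arcs generated from late labels inside the side children of $X_U$.

Put $\kappa(U,Y)=\Pr[\mathcal K(U,Y)]$. The events $\mathcal H$ and $\mathcal K$ depend on disjoint parts of $\omega$, so they are independent. Let $\mathcal G(Y,S)$ be the event that all layers are tame. For regular $U$,

$$\Pr[\text{sealed}]\ge\Pr[\text{closed in }T]+\chi\kappa-4\eta,\tag{8}$$
$$\Pr[\text{sealed}]\ge\chi-5\eta,\tag{9}$$
$$\mathbb E[\hat y_U(T)\mathbf 1_{\mathcal G}]\le\bar y_U(\kappa+4\eta).\tag{10}$$

To prove these, exclude the event that an arc of $T^\circ\setminus T$ leaves $U$. By (6), it has probability at most $4\eta$. Outside it, a set closed in $T$ is sealed.

For (8), $U$ is also sealed on $\mathcal H\cap\mathcal K$, although it is not closed in $T$ there. Its one leaving arc with head in $C$ has been deleted. Every other arc of $T^\circ$ with tail in $U$ and head outside $C$ is covered by $\mathcal K$, because $X_U$ is tame and an early walk never leaves the heir.

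For (9), let $k=|T\cap\mathrm{out}(U)|$. The set $U$ is sealed if $k=0$, and also if $k=1$ and $\mathcal H$ holds. Regularity gives $\Pr[k=0]\ge\Pr[k\ge2]-\eta$.

For (10), the trails determine $\mathcal G$, and their heads avoid any closed $U$. By §6.3, the left side equals $\bar y_U\Pr[\text{closed},\mathcal G]$. On $\mathcal G$, all the arcs named in $\mathcal K$ belong to $T^\circ$, so being sealed implies $\mathcal K$.

### 6.5 Proof of Lemma 9

Let the given set of units have mass $A\ge1/5$, and suppose its anchored mass is less than $10^{-6}$. Let $\sigma(Y,S,g)$ be the mass of its units with run top $Y$, set $S$ and arc $g$.

Let $\mathcal U_\beta(Y,S,g)$ consist of the regular sets $U$ that are left by $g$, satisfy (4), and have $\chi(U,S)\ge\beta$. Define
$$\langle\phi\rangle_\beta=\sum_{Y,S,g}\sigma(Y,S,g)\sum_{U\in\mathcal U_\beta}\frac{\bar y_U}{c_g}\,\phi(Y,S,U).$$
Sections 6.1 and 6.2, with (5), give
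$$\langle\Pr[\text{closed in }T]\rangle_\beta\ge A-\Delta_\beta,\qquad\Delta_\beta=10^{-6}+5\eta+4\beta+O(\zeta).\tag{11}$$

Take $\beta=10^{-6}$. The dual $\hat y(T^\circ)$ pays at most $c_g$ on $g$, so (7) gives $\langle\Pr[\text{sealed}]\rangle_\beta\le A$. By (9), $\langle1\rangle_\beta\le4/\beta$. Then (8) and (11) give
$$\langle\chi\kappa\rangle_\beta\le\Delta_\beta+16\eta/\beta<6\cdot10^{-6}.\tag{12}$$

For a lower bound, let $a_S$ be the probability that $(\omega,S)$ belongs to the given set. Take two independent samples. With probability at least $a_S^2/2$, the first belongs to the set and the run containing $S$ reaches at least as high in the second as in the first. By Cauchy–Schwarz,
$$\sum\sigma(Y,S,g)\Pr[\mathcal G(Y,S)]\ge\tfrac12\sum_Sy_Sa_S^2\ge0.016,$$
where $\mathcal G(S,S)$ is the certain event.

Now take $\beta'=10^{-3}$. The random variable $\sum_{U\in\mathcal U_{\beta'}}\hat y_U(T)/c_g$ lies in $[0,1]$. By (11), its $\sigma$-weighted expected deficit from 1 is at most $\Delta_{\beta'}$. So (10) gives
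$$\langle\kappa\rangle_{\beta'}\ge0.016-\Delta_{\beta'}-16\eta/\beta\ge0.01.$$
Therefore $\langle\chi\kappa\rangle_\beta\ge\beta'\langle\kappa\rangle_{\beta'}\ge10^{-5}$, contradicting (12). ∎

## 7. Coupling the two arborescences

**Pairing units.** Pair the units of $T$ with the units of $F$ that have the same arc $e$. Give each pair the product of their masses divided by $\max(p_e^+c_e^+,p_e^-c_e^-)$, and call this measure $\nu$. Its marginals are dominated by the two unit measures. By Lemma 3, its total mass is $1+O(\zeta)$.

Let $a$ and $a'$ be the runs of the two units. After reversing all arcs if necessary, the pairs with $\ell(a')\le\ell(a)$ have mass at least $0.45$. Restrict $\nu$ to these pairs. The units of $T$ on which its marginal has density at least $1/5$ then have mass at least $1/5$.

Mark the pairs as in §6. By Lemma 9, the anchored pairs have $\nu$-mass at least $2\cdot10^{-7}$. Call an anchored pair, with unit $(\omega,S)$ of $T$ and mark $U$, *good* if

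- both runs are flexible;
- the top $Y$ of $a$ is stable;
- the interval from $Y$ to $S$, including both ends, has weight at least $\varepsilon\ell(a)$;
- $F$ leaves $U$ exactly once.

These conditions exclude mass at most $6\varepsilon$, $4\eta$, $2\varepsilon$ and $O(\zeta)$, respectively. The last bound follows from (3) and $c^-\le3c$. So the good pairs have mass at least $10^{-7}$.

In a good pair, the only arc of $F$ leaving $U$ is $g_S$, and $U$ contains the tail of $g_Y$. Hence $S$ is a shortcut target, and $s(a)\ge\varepsilon\ell(a)$.

**Sharing proposals.** Let $\nu(a,a',S,U)$ be the mass of the marked pairs with these data. Given the data, the two samples are independent, with their laws conditioned on $a$ and $a'$ occurring. Put
$$\mu(a,a')=\frac1{\ell(a)}\sum_{S,U}\nu(a,a',S,U).$$
Since $\ell(a')\le\ell(a)$, the two marginals of $\mu$ are at most $\pi^+$ and $\pi^-$, the run probabilities of $T$ and $F$.

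Let $N=\lceil4\cdot10^7/\psi^2\rceil$, and let $R_0$ be a Poisson process of pairs with intensity $\mu/N$. Add independent Poisson processes to its two projections to obtain $R^\pm$ with intensities $\pi^\pm$. Apply the samplers of Lemma 8, with independent private randomness. This couples $T$ and $F$ without changing either law.

The coupling is weak. Write $R^+$ as a sum of $N$ independent identically distributed processes, with only the first depending on $R_0$. For any event on the plus side, the centred conditional expectations given these summands are orthogonal and have equal variance. So its conditional probability given $R_0$ has variance at most $1/N$. The same holds on the minus side, and the two sides are independent given $R_0$. Therefore
$$\Pr[B^+\cap B^-]\ge\Pr[B^+]\Pr[B^-]-1/N\tag{13}$$
for all events $B^+$ and $B^-$ on the respective sides.

**Counting the saving.** Count $s(a)$ only when $a$ is the sole proposal with its top and comes from a point $(a,a')$ of $R_0$. No run is counted twice. By the Mecke formula [14], the expected sum over points of $R_0$ is obtained by adding each possible point to the process and weighting it by its intensity.

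Fix anchored data $(a,a',S,U)$ that satisfy the weight condition, and run the samplers on $R^++a$ and $R^-+a'$. Let $B^+$ be the event that $a$ is the sole proposal with its top, occurs, is flexible and has a stable top. Let $B^-$ be the event that $a'$ occurs and is flexible, and that $F$ leaves $U$ once.

By Lemma 8, $\Pr[B^+]\Pr[B^-]$ is at least $\psi^2$ times the conditional $\nu$-probability that the pair is good. Summing with (13),
$$\mathbb E\sum_as(a)\ \ge\ \frac\varepsilon N\Big(10^{-7}\psi^2-\frac2N\Big)\ \ge\ \frac{10^{-7}\varepsilon\psi^2}{2N}=:\gamma.$$

The constant $\gamma>0$ does not depend on $\zeta$. Lemma 6 gives $\mathbb Ef^+(F)\le1+O(\zeta)-\gamma$, while Lemma 3 gives $\mathbb Ef^+(F)\ge1-O(\zeta)$. For sufficiently small $\zeta$, this is a contradiction.

So one of the three solutions has expected cost at most $2-\zeta^4$. Accounting for the preprocessing, Theorem 1 holds with $\delta=\zeta^4/2$. ∎
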